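\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\df}{\operatorname{def}}

\title{The Birkhoff--Lewis theorem extends below five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Birkhoff and Lewis proved in 1946 that the chromatic polynomial of a loopless planar graph is positive on $[5,\infty)$, and conjectured that it is positive on $[4,\infty)$. We give the first zero-free interval in the gap between these statements: there is an absolute constant $q_0<5$ such that the chromatic polynomial of every loopless planar graph has positive coefficients when expanded in powers of $q-q_0$. The proof rests on a local form of the five colour theorem, which says that every planar graph has a set of boundedly many vertices that can be removed by deletions and identifications made inside the set.
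\end{abstract}

\tableofcontents

\section{Introduction}

We show that the real zeros of chromatic polynomials of planar graphs stay a fixed distance below $5$. This settles the Birkhoff--Lewis conjecture on an interval $[5-\varepsilon,5)$, and answers a question recorded by Dong~\cite[Section 3]{Dong}. Our $\varepsilon$ is extremely small, and the conjecture remains open on the rest of $(4,5)$.

\subsection{Colourings, tensions and flows of plane maps}

The chromatic polynomial $P(\Gamma;q)$ of a graph $\Gamma$ counts its proper $q$-colourings when $q$ is a positive integer. Goodall, Krajewski, Regts and Vena~\cite{GKRV} carry this count over to maps: their surface Tutte polynomial has evaluations giving the number of nowhere-identity local tensions, and local flows, with values in any finite group. For a connected plane map these numbers depend only on the order $q$ of the group. They equal $q^{-1}P(\Gamma;q)$ and $q^{-1}P(\Gamma^*;q)$, where $\Gamma$ is the underlying graph and $\Gamma^*$ its dual. They therefore make sense for real $q$, and one of the oldest questions in the subject asks when they are positive.

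\subsection{Real zeros}

Birkhoff and Lewis~\cite{BL} proved that $P(\Gamma;q)>0$ for every loopless planar graph $\Gamma$ and every real $q\geq5$, and conjectured the same for $q\geq4$. The case $q=4$ is the four colour theorem. Their bound has been generalized to other minor-closed classes of graphs and matroids~\cite{Oxley,Thomassen,Woodall}, but to our knowledge no subinterval of $(4,5)$ has been shown to be free of zeros. See~\cite{Dong,Jackson} for surveys.

Positivity at $q=5$ does not by itself give such an interval. Although $P(\Gamma;4)>0$, Royle~\cite{Royle} constructed planar triangulations with real chromatic zeros tending to $4$ from below. Nor is there a zero-free neighbourhood of $5$ in the complex plane, since Sokal~\cite{Sokal} showed that planar chromatic zeros are dense in $|q-1|>1$.

\subsection{The main result}

\begin{theorem}\label{thm:main}
There is a constant $q_0\in(4,5)$ such that, for every loopless planar graph $\Gamma$ on $n$ vertices,
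\[
P(\Gamma;q)=\sum_{i=0}^{n}c_i\,(q-q_0)^i\qquad\text{with }c_0,\dots,c_n>0 .
\]
In particular, $P(\Gamma;q)>0$ for all real $q\geq q_0$.
\end{theorem}

If $v$ has degree five, then $P(\Gamma;q)$ is $(q-5)P(\Gamma-v;q)$ plus a sum of chromatic polynomials of smaller planar graphs. For $q<5$ the first term is negative, and it has to be compared with the others uniformly in $\Gamma$. Kempe changes give such a comparison at $q=5$, but they are not available for nonintegral $q$.

We use instead the reductions from the proof of the five colour theorem by identification of vertices~\cite{Kainen}. We show that a bounded number of them can always be chosen so that every vertex created by an identification is later deleted. The outcome is then a subgraph $\Gamma-X$, and every term that arises along the way can be compared with $P(\Gamma-X;q)$.

The closest earlier results are the linear bound of Postle and Thomas~\cite{PT} on critical graphs for $5$-list-colouring in a disc, and Postle's deletable subgraphs of bounded size~\cite{Postle}. These concern extending actual colourings, which is not enough when $q$ is not an integer. We borrow from~\cite{PT} the use of a deficiency, counting edges minus three times vertices. The pattern of induction, in which one identifies two vertices and then treats separately what survives and what does not, follows Dvo\v r\'ak, Kr\'al' and Thomas~\cite{DKT}. Our discharging rules are of the kind introduced by Wernicke~\cite{Wernicke}. A difficulty particular to the present problem is that none of our reductions applies inside a piece of the triangular lattice. We therefore need an inequality in which boundary running through such a piece costs nothing (Proposition~\ref{prop:ineq}).

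\subsection{Organization of the paper}

In Section~\ref{sec:collapse} we define collapsible sets and state that every planar graph has a small one (Theorem~\ref{thm:collapse}). In Section~\ref{sec:pos} we deduce Theorem~\ref{thm:main} and give its consequences for the Tutte polynomial. The proof of Theorem~\ref{thm:collapse} occupies Sections~\ref{sec:rigid} and~\ref{sec:global}. Section~\ref{sec:concl} contains some open problems.

\section{Collapsible sets}\label{sec:collapse}

\subsection{The chromatic polynomial}

Graphs are finite and, unless stated otherwise, simple. Parallel edges created by an identification are replaced by a single edge. We write $P(\Gamma)$ for $P(\Gamma;q)$. This polynomial is zero if $\Gamma$ has a loop, and for every edge $e$
\begin{equation}\label{eq:dc}
P(\Gamma)=P(\Gamma\backslash e)-P(\Gamma/e).
\end{equation}

\begin{lemma}[\cite{Oxley,Thomassen,Woodall}]\label{lem:vertex}
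Let $v$ have neighbours $u_1,\dots,u_d$. For $i<j$, obtain $\Gamma_{ij}$ from $\Gamma-v$ by identifying $u_i$ with $u_j$ and joining the new vertex to $u_1,\dots,u_{i-1}$. Then each $\Gamma_{ij}$ is a minor of $\Gamma$, possibly with a loop, and
\[
P(\Gamma)=(q-d)P(\Gamma-v)+\sum_{i<j}P(\Gamma_{ij}).
\]
\end{lemma}
\begin{proof}
A $q$-colouring of $\Gamma-v$ has $q-d+k$ extensions to $v$, where $k$ counts the $u_j$ whose colour appears earlier in the list. Classify such a $u_j$ by the first $u_i$ of that colour. To obtain $\Gamma_{ij}$ as a minor, contract $vu_i$ and $vu_j$ and delete the unwanted edges at~$v$.
\end{proof}

\subsection{A local five colour theorem}

\begin{definition}\label{def:moves}
Let $\Gamma$ be a planar graph and $X$ a set of its vertices, which we call \emph{free}. The following moves are allowed.
\begin{itemize}
\item[\rm(M1)] Delete a free vertex of degree at most four.
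\item[\rm(M2)] Delete a free vertex of degree five and identify two of its neighbours that are free and nonadjacent.
\item[\rm(M3)] Identify two nonadjacent free vertices that could be joined by an edge without losing planarity.
\end{itemize}
A vertex formed by identification is free. The set $X$ is \emph{collapsible} if some sequence of moves removes all free vertices, and so leaves $\Gamma-X$. It is \emph{rigid} if it has no nonempty collapsible subset.
\end{definition}

Every vertex of a rigid set has degree at least five. The effect of (M2) can also be obtained at a vertex of smaller degree, by (M1) followed by (M3).

\begin{lemma}\label{lem:basic}
Let $\Gamma$ be a planar graph.
\begin{itemize}
\item[\rm(i)] If $Y$ is collapsible in $\Gamma$ and $Y'$ is collapsible in $\Gamma-Y$, then $Y\cup Y'$ is collapsible in~$\Gamma$.
\item[\rm(ii)] If $Y$ is collapsible in $\Gamma$ and $\Gamma'$ is a subgraph, then $Y\cap V(\Gamma')$ is collapsible in $\Gamma'$.
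\item[\rm(iii)] $V(\Gamma)$ is collapsible.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) is clear. For (ii), follow the moves made in $\Gamma$, keeping a subgraph of the current graph. Suppose a move deletes a vertex present in the subgraph. If it has degree five there, copy the move, and otherwise delete it by (M1). If two vertices of the subgraph remain to be identified, use (M3). This is allowed because joining them gives a minor of a planar graph. For (iii), a planar graph has a vertex of degree at most five, and contains no $K_5$.
\end{proof}

\begin{theorem}\label{thm:collapse}
There is a constant $B$ such that every nonempty planar graph has a nonempty collapsible set of at most $B$ vertices.
\end{theorem}

We prove this in Sections~\ref{sec:rigid} and~\ref{sec:global}.

\section{Positivity}\label{sec:pos}

\subsection{The chromatic polynomial of a planar graph}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
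Put $\gamma=10^{-B-1}$, $\varepsilon=\gamma^{2B}$, $q_0=5-\varepsilon$ and $t=q-q_0$. For polynomials, write $A\succeq A'$ if $A-A'$ has nonnegative coefficients in $t$. Thus $1+t\preceq q\preceq5(1+t)$.

We use induction on the number of vertices, and then on the number of nonadjacent pairs. The empty graph has $P=1$. By~\eqref{eq:dc} we may assume that no edge can be added to $\Gamma$ without losing planarity. Take $X$ from Theorem~\ref{thm:collapse}, fix a sequence of moves removing it, and put $R=P(\Gamma-X)$. The first move is not (M3).

Let $H$ be a planar graph with at most $|V(\Gamma)|$ vertices that contains $\Gamma-X$ as a subgraph and has $f$ further vertices. Delete the edges not in $\Gamma-X$ one at a time. Each contraction appearing in~\eqref{eq:dc} has $P\succeq0$ by induction, so
\begin{equation}\label{eq:upper}
P(H)\preceq q^fR .
\end{equation}
Suppose further that $H$ occurs in our sequence, or arises from such a graph by deleting a free vertex. A free vertex then has at most five neighbours that are not free, since these remain its neighbours until it is removed. So at most $8f$ edges meet free vertices. Applying~\eqref{eq:upper} to each contraction gives $P(H)\succeq q^fR-8fq^{f-1}R$. Hence
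\[
(1+t)^fR\preceq P(H)+8f\,5^{f-1}(1+t)^{f-1}R .
\]
As $1+8f\,5^{f-1}\leq\gamma^{-1}$, it follows for $f\geq1$ and $0<c\leq1$ that
\begin{equation}\label{eq:boost}
P(H)\succeq c(1+t)^{f-1}R\quad\text{implies}\quad P(H)\succeq\gamma c(1+t)^fR .
\end{equation}

We claim that each graph $H$ in the sequence satisfies $P(H)\succeq\gamma^{2f}(1+t)^fR$, where $f$ is its number of free vertices. This holds for the last graph. Suppose it holds for the successor $H'$ of $H$.

If the move is (M1), Lemma~\ref{lem:vertex} gives $P(H)\succeq\frac12(1+t)P(H')$. If it is (M3), then~\eqref{eq:dc} gives $P(H)\succeq P(H')$, and we apply~\eqref{eq:boost}.

Suppose the move is (M2) at $v$. Then $H'$ arises from $H-v$ by (M3), so in the same way $P(H-v)\succeq\gamma^{2f-3}(1+t)^{f-1}R$. Apply Lemma~\ref{lem:vertex} with the identified neighbours listed first, and then~\eqref{eq:upper}:
\begin{align*}
P(H)&\succeq P(H')+tP(H-v)-\varepsilon P(H-v)\\
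&\succeq\bigl[\gamma^{2f-4}(1+t)^{f-2}+\gamma^{2f-3}t(1+t)^{f-1}-\varepsilon5^{B}(1+t)^{f-1}\bigr]R\\
&\succeq(\gamma^{2f-3}-\varepsilon5^B)(1+t)^{f-1}R\;\succeq\;\gamma^{2f-2}(1+t)^{f-1}R .
\end{align*}
Now~\eqref{eq:boost} proves the claim. In particular $P(\Gamma)\succeq\gamma^{2|X|}(1+t)^{|X|}P(\Gamma-X)$, which completes the induction.
\end{proof}

\subsection{The Tutte polynomial and $K_5$-minor-free graphs}

Write $T(\Gamma;x,y)$ for the Tutte polynomial, and $\operatorname{rk}(\Gamma)$ for the number of vertices of $\Gamma$ minus its number $k$ of components.

\begin{corollary}
Let $\Gamma$ be a planar graph, with multiple edges allowed. If $\Gamma$ is loopless, then $(-1)^{\operatorname{rk}(\Gamma)}T(\Gamma;x,y)>0$ whenever $0\leq y<1$ and $(1-x)(1-y)\geq q_0$. If $\Gamma$ is bridgeless, then its flow polynomial is positive on $[q_0,\infty)$.
\end{corollary}
\begin{proof}
With $q=(1-x)(1-y)$, the expansion of the Potts partition function by its set of monochromatic edges reads
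\[
q^k(y-1)^{\operatorname{rk}(\Gamma)}T(\Gamma;x,y)=\sum_{A\subseteq E(\Gamma)}y^{|A|}P(\Gamma/A;q).
\]
All terms are nonnegative, and the term $A=\emptyset$ is positive. The statement about flows follows by planar duality.
\end{proof}

\begin{corollary}\label{cor:K5}
If $\Gamma$ is loopless and has no $K_5$ minor, then $P(\Gamma;q)>0$ for all $q\geq q_0$.
\end{corollary}
\begin{proof}
By the same induction we may assume that $\Gamma$ is edge-maximal without a $K_5$ minor. By Wagner's theorem~\cite{Wagner}, $\Gamma$ is planar, or is the cubic graph $V_8$, or is the union of two smaller graphs $\Gamma_1,\Gamma_2$ meeting in a clique $K_j$ with $j\leq3$. In these cases use, respectively, Theorem~\ref{thm:main}, Lemma~\ref{lem:vertex}, and the identity $P(\Gamma)=P(\Gamma_1)P(\Gamma_2)/P(K_j)$.
\end{proof}

\section{Rigid regions}\label{sec:rigid}

In this section $\Gamma$ is a graph embedded in the sphere. Degrees are taken in $\Gamma$ unless another graph is named.

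\subsection{Regions and deficiency}

A \emph{region} is a nonempty set $X$ of vertices such that $\Gamma-X$ is nonempty and connected. The face of $\Gamma[X]$ containing $\Gamma-X$ is the \emph{outer} face. The other faces are \emph{inner}, and an inner face is \emph{big} if it has length at least four. A \emph{corner} of $\Gamma[X]$ is the angle between two consecutive edges at a vertex; an isolated vertex has one corner. Vertices and corners incident with the outer face are called outer, and the others inner.

For $u\in X$, let $r(u)$ be the number of neighbours of $u$ outside $X$. For any set $Y$ of vertices, let $n_5(Y)$ be the number of its vertices of degree five, and put
\[
\df(Y)=\#\{\text{edges with at least one end in }Y\}-3|Y|.
\]
Suppose that $X$ is connected, meaning that $\Gamma[X]$ is. Let $\ell(X)$ be the length of the walk around the outer face, and let $h(X)$ be the sum of $|f|-3$ over the inner faces $f$. Euler's formula gives
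\begin{equation}\label{eq:euler}
\df(X)=3+\sum_{u\in X}(\deg u-6)+h(X)+\ell(X).
\end{equation}

The \emph{filling} of a nonempty set $Y\subseteq X$ is obtained by adding to $Y$ all components of $\Gamma-Y$ other than the one containing $\Gamma-X$. It is a region contained in $X$. Its deficiency is at most $\df(Y)$, because a planar graph on $k$ vertices has at most $3k$ edges.

Let $X$ be a rigid region. By Lemma~\ref{lem:basic}(iii), each component of $\Gamma[X]$ has a neighbour outside $X$, so each is itself a region. If $|X|\leq5$, then every vertex of $X$ has a neighbour outside $X$, and $\Gamma[X]$ is outerplanar. In that case $\df(X)\geq2$. If $2\leq|X|\leq5$, then $\df(X)\geq3$, with equality only if all degrees are five and $\Gamma[X]$ is maximal outerplanar (an edge or a triangulated polygon). We call a rigid region \emph{exceptional} if $|X|\leq5$ and $\df(X)\leq3$.

\subsection{Plates}

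Let $\Lambda$ be the triangular lattice on $\mathbb Z^2$, in which two points are adjacent if they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,1)$. Let $\Lambda_k$ be the hexagon $|i|,|j|,|i-j|\leq k$.

\begin{definition}
A \emph{plate} is a set $W$ of vertices inducing a copy of $\Lambda_{12}$, such that each vertex of $W$ has degree six and its six neighbours are the vertices of a cycle.
\end{definition}

A vertex of $W$ is \emph{interior}, a \emph{side vertex} or \emph{extreme} according as it has six, four or three neighbours in $W$. These neighbours are consecutive on its $6$-cycle.

Every vertex of $\Lambda_{12}$ is the point $(0,0)$ of a copy of the rhombus $[0,6]^2$ in $\Lambda_{12}$. Indeed, by symmetry we may take the vertex to be $(-\alpha,-\beta)$ with $0\leq\beta\leq\alpha\leq2\beta$, and then a translate of the rhombus fits.

\begin{lemma}\label{lem:seed}
Let $S=\{(0,0),(0,1)\}\cup([1,5]\times[0,5])\subset\Lambda$. Suppose that a planar graph contains an induced copy of $S$, or of $S\cup\{(0,2)\}$, in which all vertices have degree at most six and $(0,0)$ has degree at most five. In the first case, suppose also that $(0,1)$ has degree at most five. Then the copy is collapsible.
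\end{lemma}
\begin{proof}
Write $ij$ for $(i,j)$. Delete $00$, identifying $01$ and $10$ to form $m_1$, and then delete $11$. Delete $22$, identifying $12$ and $33$ to form $m_2$, and then delete $23$. Each of
\[
21,32,31,20,30,41,40,42,43,51,50,52,53,54,44,55,45,34,35,24,25,13,14,15
\]
in turn has lost two neighbours, and can be deleted. Now $m_2$ has degree at most two, and we delete it. The vertex $m_1$ has at most three neighbours coming from $01$ and two from $10$. In the first case it has at most two from $01$, so it can be deleted. In the second case $02$ has lost $12$ and $13$, so we delete $02$ and then $m_1$.
\end{proof}

\begin{definition}
A subset $\Sigma$ of a region $X$ is \emph{soft} if every vertex of $\Sigma$, and each of its neighbours in $X$, lies in a plate contained in $X$. Given such a set, a corner of $\Gamma[X]$ is \emph{soft} if it is at a vertex of $\Sigma$ and contains an edge leaving $X$. All other outer corners are \emph{rough}. We put
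\[
\tau(X)=\df(X)-3-\#\{\text{soft corners}\},
\]
and we put $\sigma(X)=\frac12$ if $X$ has a rough corner and $\sigma(X)=0$ otherwise.
\end{definition}

The set $\Sigma$ is suppressed in this notation, and may be empty. The rest of the section is devoted to the following inequality, in which $\delta=10^{-5}$.

\begin{proposition}\label{prop:ineq}
Let $X$ be a rigid region that is not exceptional. Then, for any soft set,
\[
\tau(X)\geq\delta\,n_5(X)+\sigma(X).
\]
\end{proposition}

\subsection{Splitting a rigid region}

Let $X$ be a connected rigid region with soft set $\Sigma$. In this subsection all plates are understood to be contained in $X$.

\begin{definition}
A \emph{fork} is a triple $(v,a,b)$ of vertices of $X$ in which $v$ has degree five and $a,b$ are distinct nonadjacent neighbours of $v$. Let $K$ be the component containing $v$ of the graph induced by the vertices of degree five in $X\setminus\{a,b\}$. The fork is \emph{tight} if both of the following hold.
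\begin{itemize}
\item[\rm(T1)] No vertex of degree six in $X$ is adjacent to all of $v,a,b$.
\item[\rm(T2)] Either $K=\{v\}$, or $K$ is maximal outerplanar and contains all common neighbours of $a$ and $b$.
\end{itemize}
The fork is \emph{proper} if $r(a)+r(b)\leq4$ and, in addition, either {\rm(T1)} fails or neither $a$ nor $b$ lies in a plate.
\end{definition}

Fix a proper fork. Applying (M2) to it gives a plane graph $\Gamma_1$, in which $a$ and $b$ have become one vertex $m$. Let $X_1$ be the resulting set of free vertices, and let $Y$ be a maximal collapsible subset of $X_1$. Then $m\notin Y$, for otherwise $(Y\setminus\{m\})\cup\{v,a,b\}$ would be collapsible in $\Gamma$. Put
\[
\Gamma'=\Gamma_1-Y,\qquad X'=X_1\setminus Y .
\]
By Lemma~\ref{lem:basic}(i), $X'$ is a rigid region of $\Gamma'$. By Lemma~\ref{lem:basic}(ii), it follows that
\begin{equation}\label{eq:absorb}
\text{if $Y_0\subseteq Y$ and $U\subseteq X_1\setminus Y_0$ is collapsible in $\Gamma_1-Y_0$, then $U\subseteq Y$.}
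\end{equation}
For example, a vertex violating (T1) has degree four in $\Gamma_1$, and so lies in $Y$.

Call a plate \emph{intact} if it avoids $Y\cup\{a,b\}$ and all its vertices have degree six in $\Gamma'$. An intact plate is a plate of $\Gamma'$.

\begin{lemma}\label{lem:plate}
A plate that is not intact is contained in $Y\cup\{a,b\}$.
\end{lemma}
\begin{proof}
Let $W$ be such a plate. Since $v\notin W$, neither $a$ nor $b$ is interior to $W$.

It is enough to find two adjacent interior vertices of $W$ in $Y$. Indeed, by~\eqref{eq:absorb}, a vertex of $W\setminus\{a,b\}$ with two neighbours in $Y$ lies in $Y$. So $Y$ then contains all interior vertices, and all side vertices other than $a,b$. An extreme vertex other than $a,b$ loses its interior neighbour, and either loses another neighbour or is adjacent to both $a$ and $b$. Hence it too lies in $Y$.

\emph{Case 1: there is $y\in W\cap Y$ adjacent to every vertex of $W\cap\{a,b\}$.} Choose coordinates with $y=(-1,-1)$ and $[-1,5]^2\subseteq W$. The only neighbour of $y$ in $S\cup\{(0,2)\}$ is the interior vertex $(0,0)$, so this set avoids $a$ and $b$. It is collapsible in $\Gamma_1-y$ by Lemma~\ref{lem:seed}, and so lies in $Y$ by~\eqref{eq:absorb}.

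\emph{Case 2: $W$ avoids $Y\cup\{a,b\}$.} Some vertex of $W$ has degree at most five in $\Gamma'$. Taking it as $(0,0)$, Lemma~\ref{lem:seed} contradicts the rigidity of $X'$.

\emph{Case 3: neither of the above.} We may assume that $a\in W$. As the fork is proper, some $w\in Y$ is adjacent to $v,a,b$, and $w\notin W$ since Case~1 does not apply. Consider the $6$-cycle around $a$. If $a$ is a side vertex, each of its two neighbours along the boundary of $W$ is adjacent to $v$ or $w$. If $a$ is extreme, at least one of them is. A side of $W$ has twelve edges, so we can choose coordinates in which a side lies on the line $i=0$, $a=(0,-1)$, $[0,5]^2\subseteq W$, and $(0,0)$ is adjacent to $v$ or $w$. The points of $S$ with $i\geq1$ are interior.

If $b=(0,1)$, then $(0,0)$ has degree at most four in $\Gamma_1-w$, so it lies in $Y$ and we are in Case~1. If $b=(0,2)$, then the remark about side vertices, applied to $b$, shows that $(0,1)$ is adjacent to $v$ or $w$. Then $S$ is collapsible in $\Gamma_1-w$. Otherwise $S\cup\{(0,2)\}$ is collapsible in $\Gamma_1-w$. In either case $S\subseteq Y$.
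\end{proof}

Add to $Y\cup\{v\}$ whichever of $a,b$ lie in a plate, and let $Z$ be the filling of the resulting set in $\Gamma$. It is a rigid region of $\Gamma$. Let $k$ be the number of common neighbours of $a$ and $b$ outside $Y\cup\{v\}$. Quantities attached to $X'$ are computed in $\Gamma'$.

\begin{lemma}\label{lem:split}
The sets $\Sigma\setminus Y$ and $\Sigma\cap Y$ are soft in $X'$ and $Z$ respectively. With these soft sets:
\begin{itemize}
\item[\rm(i)] $\tau(X)\geq\tau(X')+\tau(Z)+k$ and $n_5(X)\leq n_5(X')+n_5(Z)+2$;
\item[\rm(ii)] $\sigma(X')\geq\sigma(X)$, and $\sigma(Z)=\frac12$ unless $Z=X$;
\item[\rm(iii)] if the fork is not tight and $Z$ is exceptional, then $\tau(Z)+k\geq1$.
\end{itemize}
\end{lemma}
\begin{proof}
As $v$ lies in no plate, $\Sigma$ avoids $v,a,b$. Let $u\in\Sigma\cap Y$. No plate containing $u$ or a neighbour of $u$ is intact, so all such plates lie in $Z$ by Lemma~\ref{lem:plate}.

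Now let $u\in\Sigma\setminus Y$. It lies in an intact plate, so it has no neighbour in $Y\cup\{v\}$. It is not adjacent to $a$ either. Otherwise $a$ would lie in a plate, and its other five neighbours would be in $Y\cup\{v\}$: three in that plate, $v$, and a vertex violating (T1). Two of these would be adjacent to $u$. Likewise $u$ is not adjacent to $b$. So the neighbours of $u$ in $X$ lie in intact plates.

This proves the first assertion. It also shows that the soft corners of $X$ are exactly those of $X'$ together with those of $Z$.

(i) Counting edges gives $\df(X)=\df(X')+\df(Y\cup\{v\})+k-3$. If $a$ lies in a plate, it has at least three neighbours in $Y$, so adding it does not increase the deficiency. The same holds for $b$. Hence $\df(Z)\leq\df(Y\cup\{v\})$, and the first inequality follows. For the second, a vertex of degree five that survives in $X'$ still has degree five, by rigidity.

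(ii) If $X'$ has no rough corner, then some facial walk of $\Gamma'[X']$ uses only soft corners. This walk is then the outer walk of $\Gamma[X]$, so $X$ has no rough corner. If $Z\neq X$, then some vertex of $Z$ has a neighbour in $X\setminus Z$. This vertex is not in $\Sigma\cap Y$, so it has a rough corner in $Z$.

(iii) An exceptional region contains no plate and no inner vertex, so $Z=Y\cup\{v\}$. It is connected and all its vertices have degree five, so $Z\subseteq K$ and (T1) holds. Repeated use of~\eqref{eq:absorb} gives $K\subseteq Y\cup\{v\}$, so $Z=K$. Since (T2) fails, $|K|\geq2$ and $k\geq1$. Finally, $|K|\geq2$ gives $\tau(Z)=0$.
\end{proof}

\subsection{Discharging}

Let $X$ be a connected rigid region with at least two vertices and with a soft set. Put $H=\Gamma[X]$, and assume in this subsection that
\begin{equation}\label{eq:tri}
\text{every triangle of $H$ bounds an inner face.}
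\end{equation}
Then $H$ contains no $K_4$, and opposite vertices of an inner face of length four are nonadjacent. In either case the contrary would make all faces of $H$ inner.

Give each vertex $u$ the \emph{charge} $\deg u-6$ plus its number of rough corners, and give each inner face $f$ the charge $|f|-3$. By~\eqref{eq:euler} the total charge is $\tau(X)$. An inner vertex of degree five has charge $-1$, and we call it \emph{needy}. All other charges are nonnegative. We move charge as follows.
\begin{itemize}
\item A big face divides its charge equally among its corners at needy vertices, if any.
\item A vertex of degree at least seven assigns $\frac17$ to each of its corners. This amount is divided equally among the needy vertices, if any, among the two neighbours that bound the corner.
\end{itemize}
No face or vertex sends more than it has.

Let $v\in X$ have degree five. Call an edge $vw$ \emph{central} if it lies on two triangular inner faces $vwa$ and $vwb$. Then $(v,a,b)$ is a fork. Suppose it is tight. By (T1), $\deg w\neq6$. Also $K\subseteq\{v,w\}$, for otherwise (T2) would put $vw$ in a triangle avoiding $a$ and $b$, contrary to~\eqref{eq:tri}. Thus
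\begin{equation}\label{eq:central}
\begin{minipage}{0.85\textwidth}
$\deg w\neq6$, and $v$ has no neighbour of degree five in $X\setminus\{w,a,b\}$. If $\deg w=5$, then $w$ has none in $X\setminus\{v,a,b\}$.
\end{minipage}
\end{equation}

Call a needy vertex $v$ \emph{tame} if all its neighbours have $r\leq2$ and every proper fork $(v,a,b)$ is tight.

\begin{lemma}\label{lem:discharge}
Suppose that $v$ is tame, as is every needy vertex sharing a face with it. Then $v$ receives at least $\frac{23}{21}$.
\end{lemma}
\begin{proof}
We begin with three observations about any tame vertex $v$.

First, $v$ has no neighbour $w$ in a plate contained in $X$. Otherwise its two neighbours on the $6$-cycle around $w$ would give a proper fork violating (T1). So all forks at $v$ are proper, and hence tight.

Second, the neighbours $v',v''$ bounding a corner of a big face at $v$ do not both have degree five. Suppose they do, and choose nonadjacent $a,b$ among the other three neighbours. Then $K$ contains $v,v',v''$ and is maximal outerplanar, so the two or three neighbours of $v$ in $K$ form a path. By~\eqref{eq:tri}, $v'$ and $v''$ are separated at $v$ by one or two triangular faces. Together with the big face, this gives $\deg v\leq3$, a contradiction.

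Third, if $vw$ is central and $\deg w=5$, then $v$ lies on no face of length four. Let $vwa$ and $vwb$ be the triangles on $vw$, and suppose that $va'xb'$ is a face. Let $K'$ be the component belonging to the fork $(v,a',b')$. It contains $w$, so it is maximal outerplanar and contains $x$. By~\eqref{eq:central}, a triangle of $K'$ containing $v$ or $w$ is $vwa$ or $vwb$. Every edge of these triangles contains $v$ or $w$, and the triangles of $K'$ are connected through shared edges. Hence $K'\subseteq\{v,w,a,b\}$, although $x$ is not adjacent to $v$.

Now let $v$ be as in the statement. By the second observation, a big face at $v$ has no three consecutive needy corners. So it sends each needy corner at least $\frac12$, and at least $\frac23$ if its length is five or more. Let $j$ be the number of corners of big faces at $v$.
\begin{itemize}
\item If $j\geq3$, then $v$ receives at least $\frac32$.
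\item If $j=2$, then some edge $vw$ is central. If $\deg w\geq7$, then $v$ receives at least $1+\frac17$. If $\deg w=5$, it receives at least $\frac43$.
\item If $j=1$, list the neighbours as $u_1,\dots,u_5$ with $vu_2,vu_3,vu_4$ central. By~\eqref{eq:central}, only $u_3$ can have degree five, and $u_2,u_4$ have degree at least seven. Each of $u_2,u_4$ sends at least $\frac3{14}$. If $\deg u_3=5$, then $v$ receives at least $\frac23+\frac37=\frac{23}{21}$. Otherwise it receives at least $\frac12+\frac67$.
\item If $j=0$, then by~\eqref{eq:central} all neighbours have degree at least seven, and $v$ receives $\frac{10}7$.\qedhere
\end{itemize}
\end{proof}

\subsection{The deficiency of a rigid region}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
Take a counterexample with $|X|$ least, over all plane graphs and all soft sets, and put $H=\Gamma[X]$. Then $|X|\geq6$, since a smaller rigid region that is not exceptional has $\tau\geq1$. Every rigid region with fewer vertices satisfies $\df\geq2$ and $\tau\geq\delta n_5-1-\delta$.

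\medskip\noindent\emph{Step 1: $H$ is connected and satisfies~\eqref{eq:tri}.}
If $X$ has $c\geq2$ components $X_i$, then
\[
\tau(X)=\sum_i\tau(X_i)+3(c-1)\geq\delta n_5(X)+\tfrac12 .
\]
So $H$ is connected. Given a triangle of $H$, consider the vertices on the side that does not contain $\Gamma-X$. If there are any, they form a smaller rigid region, which has $\df\leq0$ by Euler's formula. This is impossible.

\medskip\noindent\emph{Step 2: if $U\subseteq X$ avoids all plates in $X$ and $|U|\leq4$, then at most $3|U|$ edges join $U$ to itself or to $\Gamma-X$.}
Suppose not. The filling $X^-$ of $X\setminus U$ is a proper subset of $X$ with the same soft corners, and $\tau(X)\geq\tau(X^-)+1$. If $X^-$ is exceptional, then $\tau(X^-)=0$, as $|X^-|\geq2$, and $n_5(X)\leq9$. Otherwise $\tau(X^-)\geq\delta(n_5(X)-4)$. In both cases $X$ is not a counterexample.

\medskip\noindent\emph{Step 3: if $u\in X$ is adjacent in $H$ to an inner vertex and to a vertex of degree five (possibly the same one), then $r(u)\leq2$.}
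If $u$ lies in a plate in $X$, it has at least four neighbours in $X$, and we are done. Otherwise $r(u)\leq3$ by Step~2. Suppose that $r(u)=3$. If $\deg u=5$, then both edges of $H$ at $u$ lie on the outer face, so $u$ has no inner neighbour. Hence $\deg u\geq6$.

The region $X\setminus\{u\}$ has the same $\tau$ and $n_5$ as $X$, and has a rough corner at a neighbour of $u$. By minimality it is exceptional. It therefore consists of a path $x_1x_2x_3x_4$ and a vertex $z$ joined to all four, all of degree five, and $\tau(X)=0$. Since $u$ has positive charge, there is a needy vertex, which can only be $z$. It follows that $\deg u=6$ and that there is no big face. So $H$ is a wheel with hub $z$ and rim $ux_1x_2x_3x_4$. Delete $z$, identifying $x_1$ with $x_3$, and then delete $x_2,x_4,u$ and the new vertex. This collapses $X$, a contradiction.

\medskip\noindent\emph{Step 4: every proper fork is tight.}
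Suppose $(v,a,b)$ is proper and not tight, and form $X'$ and $Z$. Since $\df(X')\geq2$, at least five edges leave $X'$. At most four of them are at $m$. So some vertex of $X'\setminus\{m\}$ has a neighbour outside $X$, and hence $Z\neq X$ and $|X'|\geq2$.

Suppose $X'$ is exceptional. The vertices of $U=X'\setminus\{m\}$ have degree five in $\Gamma'$, so they avoid all plates in $X$ by Lemma~\ref{lem:plate}. The number of edges joining $U$ to itself or to $\Gamma-X$ is $3|X'|+3-5=3|U|+1$. This contradicts Step~2.

So the proposition applies to $X'$. If $Z$ is not exceptional, it applies to $Z$ too, and Lemma~\ref{lem:split} gives $\tau(X)\geq\delta(n_5(X)-2)+\sigma(X)+\frac12$. If $Z$ is exceptional, the same lemma gives $\tau(X)\geq\delta(n_5(X)-7)+\sigma(X)+1$. Both contradict the choice of $X$.

\medskip
By Steps 3 and 4, every needy vertex is tame. If there are $\nu$ of them, Lemma~\ref{lem:discharge} gives
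\begin{equation}\label{eq:needy}
\tau(X)\geq\tfrac2{21}\,\nu .
\end{equation}
It remains to count the outer vertices of degree five. Let $A$ be the set of vertices of $X$ that are needy, or lie on a big face, or have positive initial charge. A vertex of $X\setminus A$ is of one of three kinds: it is in $\Sigma$; it is inner and of degree six; or it has degree five and exactly one outer corner.

\medskip\noindent\emph{Step 5: every vertex of degree five in $X$ is within distance three of $A$ in $H$.}
Suppose $v$ is not. Let $x$ be a vertex of degree five within distance two of $v$. Its neighbours in $H$ form a path $u_1,\dots,u_d$, consecutive ones spanning a triangular face with $x$. None of them is in $\Sigma$. None is inner of degree six, since by Step~3 the central edge joining it to $x$ would give a proper fork violating (T1). So they all have degree five. Working outwards from $v$, we see that all vertices within distance three of $v$ have degree five.

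For $1<i<d$ we have $r(u_i)\leq2$. Suppose $d\geq4$. The forks $(x,u_1,u_3)$ and $(x,u_2,u_4)$ violate~\eqref{eq:central}, so they are not proper. This forces $r(u_1)=r(u_4)=3$, $r(u_2)=r(u_3)=2$ and $d=4$. Then $X=\{x,u_1,\dots,u_4\}$, which is too small.

Hence each vertex within distance two of $v$ has at most three neighbours in $H$, and at least two by Step~2, and these form a path. If $v$ or one of its neighbours has three, then $H$ consists of two triangles sharing an edge. Otherwise $H$ is a triangle. Again $X$ is too small.

\medskip
The positive initial charges sum to $\tau(X)+\nu$. A vertex of positive charge has degree at most seven times its charge, and all other vertices have degree at most six. The length of a big face is at most four times its charge. Therefore $\sum_{u\in A}\deg u\leq24(\tau(X)+\nu)+5\nu$. Considering shortest paths to $A$, Step~5 and~\eqref{eq:needy} give
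\[
n_5(X)\leq\sum_{u\in A}(1+31\deg u)\leq32\bigl(24\tau(X)+29\nu\bigr)\leq11000\,\tau(X).
\]
If $n_5(X)>0$, then the integer $\tau(X)$ is at least $\max\{1,n_5(X)/11000\}\geq\frac12+\delta n_5(X)$. If $n_5(X)=0$, then $\tau(X)$ is at least the number of rough corners. So $X$ is not a counterexample.
\end{proof}

\section{Finding a small collapsible set}\label{sec:global}

For a region $X$, let $\partial X$ be the number of edges leaving it. We have $\df(X)\leq\partial X$ by planarity, and $2\df(X)=\partial X+\sum_{u\in X}(\deg u-6)$. For connected $X$, equation~\eqref{eq:euler} therefore gives
\begin{equation}\label{eq:gb}
\partial X=2\ell(X)+6-\kappa(X),\qquad\text{where}\quad\kappa(X)=\sum_{u\in X}(6-\deg u)-2h(X).
\end{equation}
A vertex of a connected region is \emph{irregular} if it is outer, or has degree other than six, or lies on a big face.

\subsection{Regions with few irregular vertices}

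\begin{lemma}\label{lem:cap}
Let $s$ and $\rho$ be positive integers. Let $X$ be a connected region of a connected plane graph, with $\sum_{u\in X}|\deg u-6|+h(X)+\ell(X)\leq s$. If $|X|$ is large enough in terms of $s$ and $\rho$, then $X$ contains a connected region $D$ with $\kappa(D)>0$ whose outer vertices are at distance more than $\rho$ in $\Gamma[X]$ from all irregular vertices of $X$.
\end{lemma}
\begin{proof}
Let $L_j$ be the set of vertices at distance $j$ in $\Gamma[X]$ from the outer vertices, and let $e_j$ be the number of edges between $L_{j-1}$ and $L_j$. Degrees are at most $s+6$, so $e_1\leq s(s+6)$ and $e_{j+1}\leq(s+6)e_j$. Call $j$ good if no $L_i$ with $|i-j|\leq\rho$ contains an irregular vertex. At most $4s(2\rho+1)$ indices are not good.

Let $j$ be good, and let $D$ be a component of the graph induced by $\bigcup_{i\geq j}L_i$. Then $D$ is a region. Its set of outer vertices is $N=D\cap L_j$, because all faces of $\Gamma[X]$ meeting $L_j$ are triangles. So $N$ is connected, and $|N|\leq\ell(D)+1$. By~\eqref{eq:gb}, the number of edges from $N$ to $L_{j+1}$ is at most
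\[
6|N|-2(|N|-1)-\partial D\leq4\ell(D)+6-\partial D=\partial D-6+2\kappa(D).
\]
If $\kappa(D)\leq0$ for all such $j$ and $D$, then $e_{j+1}<e_j$ whenever $j$ is good and $L_j\neq\emptyset$. In that case $\sum_je_j$, and hence $|X|$, is bounded in terms of $s$ and $\rho$.
\end{proof}

\begin{proposition}\label{prop:size}
There is a nondecreasing function $g$ such that every rigid region $X$ has at most $g(\df(X))$ vertices.
\end{proposition}
\begin{proof}
Take all soft sets to be empty. By Proposition~\ref{prop:ineq}, a rigid region has $\df\geq2$, and $\df\geq4$ unless it is exceptional. So put $g(d)=0$ for $d\leq1$, and proceed by induction on $d=\df(X)$.

If $X$ is disconnected, it has at most $d/2$ components, each of smaller deficiency. So assume that $X$ is connected and not exceptional. Then~\eqref{eq:tri} holds, as in Step~1 above. Moreover $n_5(X)\leq d/\delta$, so by~\eqref{eq:euler} the hypothesis of Lemma~\ref{lem:cap} holds with $s$ depending only on $d$.

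Suppose some proper fork with $r(a)=r(b)=0$ is not tight. Then $m$ has no neighbour outside $X'$, so $X'$ is not exceptional. By Lemma~\ref{lem:split}, $\df(X')<d$, and either $Z$ is exceptional or $\df(Z)<d$. Hence $|X|\leq|X'|+|Z|+1\leq2g(d-1)+6$.

Suppose there is no such fork. If $X$ is large in terms of $d$, take $D$ from Lemma~\ref{lem:cap} with $\rho=3$. All needy vertices in $D$ are tame. The vertices of $D$ and the inner faces of $\Gamma[D]$ exchange charge only with each other, so their total charge is nonnegative by Lemma~\ref{lem:discharge}. But this total is $-\kappa(D)-h(D)<0$.
\end{proof}

\subsection{Cutting a triangulation into pieces}

We use the following consequence of the planar separator theorem, due to Lipton and Tarjan~\cite{LT}. For every $\eta>0$ there is $M$ such that every planar graph on $k$ vertices has a set of at most $\eta k$ vertices whose removal leaves components of at most $M$ vertices.

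\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
Let $\Delta\geq104$ be a large integer, to be fixed at the end. Put
\[
\rho_0=g(104)+13,\qquad\rho_1=\rho_0+13+\Delta .
\]
Let $M$ correspond to $\eta=(13\cdot6^{\rho_1}\Delta^2)^{-1}$, put $L=\Delta M$, and let $B$ be large in terms of all these numbers. The constants implied by $O(\cdot)$ below do not depend on $\Delta$.

Suppose $\Gamma$ is a counterexample, so that every set of at most $B$ vertices is rigid. By Lemma~\ref{lem:basic}, $\Gamma$ has more than $B$ vertices and may be assumed to be a triangulation. Its minimum degree is five. Regions of $\Gamma$ have no big faces, and each of their outer corners contains an edge leaving the region.

\medskip\noindent\emph{Step 1: choosing where to work.}
Let $D$ be a smallest connected region with $\partial D\leq L$ and $|D|>g(\partial D)$. One exists, since the complement of a vertex of degree five qualifies. By Proposition~\ref{prop:size}, $D$ is not rigid, so $|D|>B$. Also $\ell(D)\leq L$, and $\sum_{u\in D}(\deg u-6)\leq L$ by~\eqref{eq:gb}. From now on, irregular means irregular in $D$, and distances are measured in $\Gamma[D]$.

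If $n_5(D)\geq\Delta L$, put $D'=D$. Otherwise Lemma~\ref{lem:cap} applies to $D$ with $\rho=\rho_1$, and we let $D'$ be the region it provides. Put $n=n_5(D')$. In both cases $n>0$, at most $n/\Delta$ edges join $D'$ to $\Gamma-D$, and
\begin{equation}\label{eq:curv}
\sum_{u\in D'}(\deg u-6)\leq n/\Delta .
\end{equation}
Let $F$ be the set of irregular vertices in $D'$. Separating the degrees five, at least seven, and six, we get
\[
\sum_{u\in F}\deg u\leq5n+7(n+n/\Delta)+6n/\Delta\leq13n .
\]
Every vertex within distance $\rho_1$ of $F$ lies in $D'$.

\medskip\noindent\emph{Step 2: if $c\in D'$ is at distance more than $\rho_0$ from $F$, then the ball of radius $12$ about $c$ is a plate.}
By the choice of $D'$, no irregular vertex is within distance $\rho_0$ of $c$. Unfolding the triangles around $c$ gives a graph homomorphism $\varphi\colon\Lambda_{14}\to\Gamma$ that takes the origin to $c$, and takes the six triangles around each point of $\Lambda_{13}$ to the six faces around its image. It suffices to show that $\varphi$ is injective on $\Lambda_{13}$.

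If not, take two closest points of $\Lambda_{13}$ with the same image. Join them in $\Lambda_{13}$ by a shortest path that turns at most once, through $60^\circ$. The image is a cycle $C$ in $D$ of length at most $26$. Consider the side of $C$ not containing $\Gamma-D$. Let $I$ be the set of vertices strictly on that side, and let $t_u$ be the number of faces on that side at $u\in C$. We have $t_u=3$, except that $t_u\geq2$ at the turn and $t_u\geq1$ where the ends meet. Euler's formula gives
\[
\sum_{u\in I}(6-\deg u)=6-\sum_{u\in C}(3-t_u)\geq3 .
\]
So some component of $\Gamma[I]$ contains a vertex of degree five. This component is a region smaller than $D$, with at most $104$ edges leaving it, so it has at most $g(104)$ vertices. Hence $c$ is within distance $\rho_0$ of an irregular vertex, a contradiction.

\medskip\noindent\emph{Step 3: choosing a radius.}
Let $x$ be at distance $d$ from $F$, where $1\leq d\leq\rho_1$. Call $x$ a \emph{saddle} if its neighbours at distance $d+1$ form more than one arc of the $6$-cycle around it. The distances around this cycle are then $d,\,d-1,\,d,\,d+1,\,d,\,d+1$.

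Suppose a vertex $y$, at distance between $2$ and $\rho_1$ from $F$, has exactly one neighbour $p$ closer to $F$. The two vertices forming a face with $yp$ are as far from $F$ as $y$ is. So $p$ also has exactly one closer neighbour, namely the one opposite $y$. It follows that a saddle is reached from $F$ along a straight path, and is the first vertex of that path after which the distance fails to increase. It is therefore determined by the first edge of the path, and there are at most $13n$ saddles.

Choose $\rho$ with $\rho_0+13<\rho\leq\rho_1$ such that at most $13n/\Delta$ saddles are at distance $\rho$ from $F$. Let $X_0$ be the set of vertices within distance $\rho$ of $F$. Then $|X_0|\leq13\cdot6^{\rho_1}n$.

\medskip\noindent\emph{Step 4: the pieces.}
Let $Q_1$ be the set of vertices in $F$ of degree greater than $\Delta$, so that $|Q_1|\leq13n/\Delta$. Choose $Q_2\subseteq X_0\setminus Q_1$ with $|Q_2|\leq n/\Delta^2$ such that, with $Q=Q_1\cup Q_2$, the components of $\Gamma[X_0\setminus Q]$ have at most $M$ vertices.

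The fillings of these components lie in $D'$, and any two are nested or else disjoint and nonadjacent. Let $X_1,\dots,X_p$ be the maximal ones. At most $L$ edges leave a component, so its filling adds at most $L$ connected regions. Each of these has at most $g(L)$ vertices, by the minimality of $D$. Thus $|X_i|\leq M+Lg(L)\leq B$, and $X_i$ is a connected rigid region. Give it its largest soft set $\Sigma_i$.

Let $E^*$ be the set of edges $xz$ with $x\in X_i\setminus\Sigma_i$ and $z\notin X_i\cup Q_1$ for some $i$. We claim that
\begin{equation}\label{eq:estar}
|E^*|=O(n/\Delta).
\end{equation}
At most $2n/\Delta$ of these edges have $z\in Q_2$ or $z\notin D$. For the others, $x$ and $z$ are at distances $\rho$ and $\rho+1$ from $F$. Only $O(n/\Delta)$ of these have $x$ a saddle or $x$ within distance $25$ of $Q_2$.

In any remaining case, the neighbours of $x$ at distance $\rho+1$ form an arc containing $z$, so they all lie outside $X_i$. Let $y$ be $x$ or one of its other neighbours, and let $c$ be the vertex twelve steps from $y$ along a shortest path to $F$. By Step~2, the ball of radius $12$ about $c$ is a plate. It contains $y$, lies in $X_0$ and avoids $Q$, so it lies in $X_i$. Hence $x\in\Sigma_i$, contrary to $xz\in E^*$. This proves~\eqref{eq:estar}.

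\medskip\noindent\emph{Step 5: counting.}
An exceptional $X_i$ either meets an edge of $E^*$ or has all its neighbours in $Q_1$. In the second case it has at least three neighbours, as $\Gamma$ is $3$-connected. By planarity, at most $2|Q_1|$ pieces are of this second kind. So $O(n/\Delta)$ pieces are exceptional, and Proposition~\ref{prop:ineq} gives
\begin{equation}\label{eq:lower}
\sum_i\tau(X_i)\geq\delta n-O(n/\Delta).
\end{equation}

Let $Q'$ be the set of vertices of $Q$ lying in no $X_i$. Every rough corner contains an edge of $E^*$ or an edge to $Q'$. Every vertex of $D'$ of degree other than six lies in $Q'$ or in some $X_i$. So~\eqref{eq:euler}, \eqref{eq:curv} and~\eqref{eq:estar} give
\[
\sum_i\tau(X_i)\leq\sum_{u\in D'}(\deg u-6)-\sum_{z\in Q'}(\deg z-6)+|E^*|+\sum_{z\in Q'}\deg z=O(n/\Delta).
\]
For $\Delta$ large enough this contradicts~\eqref{eq:lower}.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

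\subsection{The size of the interval}

The proof is effective, and gives $q_0=5-10^{-2B(B+1)}$ with $B$ as in Theorem~\ref{thm:collapse}. We have made no attempt to keep $B$ small. Collapsibility of a given configuration can be checked mechanically, so a computer search might produce a short unavoidable list.

\begin{problem}
What is the least $B$ for which Theorem~\ref{thm:collapse} holds?
\end{problem}

Even a small $B$ would not bring $q_0$ close to $4$. The argument of Section~\ref{sec:pos} treats $(q-5)P(\Gamma-v)$ as an error term, and near $q=4$ this term is as large as the others.

\subsection{Other minor-closed classes}

Corollary~\ref{cor:K5} does not extend to graphs without a $K_6$ minor. Joining a new vertex to all vertices of $\Gamma$ gives a graph with chromatic polynomial $qP(\Gamma;q-1)$. So Royle's triangulations~\cite{Royle} yield $K_6$-minor-free graphs with real zeros tending to $5$ from below, although these graphs are $5$-colourable.

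\begin{problem}
Let $\mathcal C$ be a minor-closed class whose loopless members are all $k$-colourable. When is $k$ not a limit of real chromatic zeros of graphs in $\mathcal C$?
\end{problem}

\end{document}
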